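\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}[theorem]{Main Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\x}{\mathbf{x}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{A power saving for mixed moments of $L$-functions
at two distinct speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We evaluate the mean value of $|\zeta(1/2+iat)|^2|\zeta(1/2+ibt)|^2$, where
$a\neq b$ are positive integers, with all lower order terms and a power-saving
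error. This is the counterpart for unequal speeds of Heath-Brown's theorem on
the fourth moment. We also show that Hardy functions of cusp forms, taken at
any two distinct real speeds, are orthogonal with a power saving. The
off-diagonal terms are estimated by means of the effective equidistribution
theorem of Lindenstrauss, Mohammadi \& Wang.
\end{abstract}

\section{Introduction}

For positive real numbers $a$, $b$, which we call \emph{speeds}, let
\begin{equation}
M(T;a,b)=\int_0^T|\zeta(1/2+iat)|^2|\zeta(1/2+ibt)|^2\,dt.
\end{equation}
When $a=b$, this is the fourth moment of the zeta-function. Ingham \cite{In}
found its leading term in 1926. The remaining terms depend on off-diagonal
contributions, and were determined more than fifty years later.

\begin{theorem}[Heath-Brown, \cite{HB}]\label{thm:HB}
There is a polynomial $P_4$ of degree $4$ such that for all $\epsilon>0$
\[
M(T;1,1)=TP_4(\log T)+O_\epsilon(T^{7/8+\epsilon}).
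\]
\end{theorem}

In 1982 Good \cite{G} obtained a formula of the same kind for the mean square
of the $L$-function of a cusp form. The study of unequal speeds is more
recent. Pliego \cite{P} treated products of three zeta-functions. Fouvry,
Kowalski \& Michel \cite{FKM} introduced the analogous toroidal averages, in
which $\zeta(1/2+iat)$ is replaced by $L(1/2,\chi^a)$.

With four factors one reaches the limit of what upper bounds for the
off-diagonal can give. Indeed, the approximate functional equation leads to
the inequality
\begin{equation}\label{eq:near}
\left|a\log\frac{m_1}{n_1}-b\log\frac{m_2}{n_2}\right|\ll\frac1T,
\qquad m_1n_1,\ m_2n_2\ll T.
\end{equation}
Inequalities of this type were studied by Fouvry \& Iwaniec \cite{FI} and
Huxley \cite{Hu}. One expects $T^{1+o(1)}$ solutions, and a typical solution
contributes about $1$ to the moment. Hence a power saving requires
cancellation between the solutions. If $a=b$, then \eqref{eq:near} is an
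additive divisor problem and can be analyzed with Kloosterman sums. If
$a\ne b$, this structure is lost. To our knowledge, no power-saving formula
for $M(T;a,b)$ has been obtained for any pair of distinct speeds.

We prove such formulas in three situations:
\begin{itemize}
\item for the zeta-function and all distinct integer speeds;
\item for the zeta-function and almost all real speeds;
\item for all distinct real speeds, when at least one of the two factors is
replaced by the Hardy function of a cusp form.
\end{itemize}

Let $\gamma$ be Euler's constant, and put
\begin{equation}
\mathcal L(t)=\log\frac{t}{2\pi}+2\gamma,\qquad
\mathcal F(s)=\sum_{n\ge1}\frac{2^{\omega(n)}}{n^s}=\frac{\zeta(s)^2}{\zeta(2s)}.
\end{equation}
For coprime positive integers $a\neq b$ and $\sigma=(a+b)/2$ define
\begin{multline}\label{eq:P}
\mathcal P_{a,b}(t)=\sum_{n\geq1}\frac{2^{\omega(n)}}{n^{\sigma}}
\mathcal L\Big(\frac{at}{n^b}\Big)\mathcal L\Big(\frac{bt}{n^a}\Big)\\
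=\mathcal F(\sigma)\mathcal L(at)\mathcal L(bt)
+\mathcal F'(\sigma)\big(a\mathcal L(at)+b\mathcal L(bt)\big)
+ab\,\mathcal F''(\sigma).
\end{multline}
The recipe of Conrey, Farmer, Keating, Rubinstein and Snaith discards all
oscillating terms. Here it makes the following prediction.

\begin{conj}[the recipe of \cite{CFKRS} for unequal speeds]\label{conj}
Up to a power-saving error, $M(T;a,b)$ equals $\int_0^T\mathcal P_{a,b}(t)\,dt$.
\end{conj}

\begin{mainthm}\label{main}
Let $a\neq b$ be coprime positive integers. There exists
$\delta=\delta(a,b)>0$ such that for $T\geq2$
\[
M(T;a,b)=\int_0^T\mathcal P_{a,b}(t)\,dt+O_{a,b}(T^{1-\delta}).
\]
\end{mainthm}

\begin{cor}
There are $\delta>0$ and a quadratic polynomial $P_2$ with leading coefficient
$\zeta(3/2)^2/\zeta(3)$ such that
\[
\int_0^T|\zeta(1/2+it)\zeta(1/2+2it)|^2\,dt=TP_2(\log T)+O(T^{1-\delta}).
\]
\end{cor}

For generic speeds the two factors are uncorrelated to the same precision.

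\begin{theorem}\label{generic}
For almost all $(a,b)\in(0,\infty)^2$ there exists $\delta>0$ such that
\[
M(T;a,b)=\int_0^T\mathcal L(at)\mathcal L(bt)\,dt+O_{a,b}(T^{1-\delta}).
\]
\end{theorem}

Let $f$ be a holomorphic Hecke cusp form of weight $k$ for $\SL_2(\Z)$, and
normalize $L(s,f)$ to have critical line $\Re s=1/2$. Its Hardy function
\begin{equation}
Z_f(t)=e^{i\pi k/4}(2\pi)^{-it}
\frac{\Gamma(k/2+it)}{|\Gamma(k/2+it)|}L(1/2+it,f)
\end{equation}
is real. It plays the role that $|\zeta(1/2+it)|^2$ plays for $\zeta(s)^2$.

\begin{theorem}\label{cusp}
Let $a\ne b$ be positive real numbers. There exists $\delta=\delta(a,b)>0$
such that for all such forms $f$, $g$
\begin{align}
\int_0^TZ_f(at)Z_g(bt)\,dt&\ll_{a,b,f,g}T^{1-\delta},\label{eq:fg}\\
\int_0^TZ_f(at)|\zeta(1/2+ibt)|^2\,dt&\ll_{a,b,f}T^{1-\delta}.\label{eq:fz}
\end{align}
\end{theorem}

\begin{remark}
Cauchy's inequality bounds the integral in \eqref{eq:fg} by $O(T\log T)$, and
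this is its true size when $a=b$ and $f=g$. We do not compute $\delta$. It
depends on the constants in Theorem \ref{LMW}, which is the only deep
ingredient of the proof.
\end{remark}

The method is as follows. The Fourier transform of a Hardy function of degree
two, localized at height $T$, is a function on the space of lattices
restricted to an explicit curve. By Plancherel's formula the mixed moment
becomes an integral along a curve in the product of two such spaces. This
curve lies over the graph of $x\mapsto x^{b/a}$. For $a\neq b$ that map is not
fractional linear, so the curve cannot follow a Hecke correspondence for long,
and the theorem of Lindenstrauss, Mohammadi \& Wang \cite{LMW} applies to most
of its short arcs. The two ends of the curve enter the cusp and are treated by
Fourier analysis.

Several parts of this scheme have precedents. The connection between joint
equidistribution of horocycles and moments of $L$-functions appears in the
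work of Blomer \& Michel \cite{BM}, and that between Farey fractions and
horocycles is explained by Marklof \cite{Ma}. Qualitative equidistribution of
expanding curves was proved by Shah \cite{Sh} and, for products, by Yang
\cite{Y}. Our passage from \cite{LMW} to curves uses the same standard tool,
the linearization method of Dani \& Margulis \cite{DM}. An earlier application
of \cite{LMW} in analytic number theory is due to Forni, Kanigowski \&
Radziwi\l\l\ \cite{FKR}.

Section \ref{sec:back} collects the results that we quote. In Section
\ref{sec:prelim} the moment is split into diagonal, intermediate and critical
terms, and the first of these is evaluated in Section \ref{sec:diag}. Section
\ref{sec:curve} contains the equidistribution estimate. It is applied to the
other two terms in Section \ref{sec:off}, and to cusp forms in Section
\ref{sec:cusp}.

\section{Background information}\label{sec:back}

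Implied constants may depend on the speeds, on the cusp forms and on
parameters that are declared fixed.

\subsection{Mean values in short intervals}

Good \cite{G} proved that
$\int_0^TZ_f(t)^2dt=TP_1(\log T)+O((T\log T)^{2/3})$ with a linear polynomial
$P_1$. From this and Theorem \ref{thm:HB} we get
\begin{equation}\label{eq:short}
\int_T^{T+V}\big(|\zeta(1/2+it)|^4+Z_f(t)^2\big)dt\ll V\log^4T,
\qquad T^{9/10}\le V\ll T.
\end{equation}

\subsection{Fractions}

The letter $r$, with or without indices, denotes a positive rational number.
If $r=m/n$ in lowest terms, we put $H(r)=mn$. There are $2^{\omega(n)}$
fractions with $H(r)=n$, so
\begin{equation}\label{eq:number}
\#\{r:H(r)\le K\}\ll K\log 2K.
\end{equation}
Since $2\sinh\big(\frac12\log(r/r')\big)=(mn'-m'n)/\sqrt{mnm'n'}$, we have
\begin{equation}\label{eq:spacing}
|\log r-\log r'|\gg\big(H(r)H(r')\big)^{-1/2}\qquad(r\neq r').
\end{equation}

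\subsection{The space of lattices}

Let $X=\SL_2(\R)/\SL_2(\Z)$ be the space of unimodular lattices in $\R^2=\C$,
and let $\mu$ be its invariant probability measure. Write
\[
d_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
\]
Let $\alpha(\Lambda)^{-1}$ be the length of a shortest non-zero vector of
$\Lambda\in X$. Then $\alpha>0.9$ and $\mu\{\alpha>A\}\ll A^{-2}$. A vector not
parallel to a shortest one has length at least $\alpha(\Lambda)$, and
\begin{equation}\label{eq:points}
\#\{v\in\Lambda:|v|\le\rho\}\ll
\big(1+\rho\,\alpha(\Lambda)\big)\big(1+\rho/\alpha(\Lambda)\big).
\end{equation}
For a smooth function $\Phi$ on $X$ put
$\|\Phi\|_l=\sum_D\sup\alpha^l|D\Phi|$, where $D$ runs over monomials of degree
at most $l$ in a basis of the Lie algebra. We call $\Phi$ a \emph{Schwartz
function} if all these norms are finite.

Suppose that $\|\Phi\|_l\le1$, where $l$ is a sufficiently large constant. For
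any angle $\vartheta$ and $z=x+iy$, $y>0$, write
\begin{equation}\label{eq:F}
F(z)=\Phi\big(e^{i\vartheta}y^{-1/2}(\Z+\Z z)\big)
=\sum_{n\in\Z}F_n(y)e^{2\pi inx}.
\end{equation}
We have $y^{-1/2}(\Z+\Z z)=d_{-\log y}u_x\Z^2$, so $y\partial_x$ and
$y\partial_y$ act as bounded elements of the Lie algebra. With
$F_n^*(y)=|F_n(y)|+y|F_n'(y)|$, Parseval's identity gives
$\sum_n(1+|n|y)^2F_n^*(y)^2\ll1$. By Cauchy's inequality,
\begin{equation}\label{eq:coeff}
\sum_nF_n^*(y)\ll1+y^{-1/2},\qquad
\sum_{n\ne0}\frac{F_n^*(y)}{|n|^{1/2}}\ll\log(2+1/y).
\end{equation}
Long closed horocycles equidistribute at a polynomial rate (see \cite{Sa},
\cite{St}). Thus for some absolute $\kappa_0>0$
\begin{equation}\label{eq:horo}
F_0(y)=\mu(\Phi)+O(y^{\kappa_0}).
\end{equation}

\subsection{Effective equidistribution}

Let $\SL_2(\R)$ act diagonally on $X^2$. The distance on $X^2$ comes from a
right-invariant Riemannian metric on $\SL_2(\R)^2$. Put
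\[
\Av(\varphi;S,\x)=\int_0^1\varphi(d_{\log S}u_s\x)\,ds.
\]

\begin{theorem}[Lindenstrauss, Mohammadi, Wang, Theorem 1.1 of
\cite{LMW}]\label{LMW}
There are constants $A_0,\kappa>0$ and a Sobolev norm $\mathcal S$ with the
following property. Let $\x$ belong to a compact set $\Omega\subset X^2$, let
$R\ge R_0(\Omega)$ and $S\ge R^{A_0}$. Then at least one of the following
holds:
\begin{enumerate}
\item[(i)] $|\Av(\varphi;S,\x)-(\mu\times\mu)(\varphi)|
\le\mathcal S(\varphi)R^{-\kappa}$ for all $\varphi\in C_c^\infty(X^2)$;
\item[(ii)] $\x$ lies within distance $R^{A_0}(\log S)^{A_0}/S$ of a periodic
$\SL_2(\R)$-orbit of volume at most $R$.
\end{enumerate}
\end{theorem}

Call $\varphi\in C^\infty(X^2)$ \emph{normalized} if it is $O(1)$ together
with its derivatives up to the order of $\mathcal S$. After decreasing
$\kappa$, statement (i) implies
\begin{equation}\label{eq:norm}
\Av(\varphi;S,\x)=(\mu\times\mu)(\varphi)+O(R^{-\kappa})
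\quad\text{for normalized }\varphi.
\end{equation}
To see this, take a cutoff $0\le\chi\le1$ with bounded derivatives, equal to
$1$ where both lattices have $\alpha\le A$ and supported where both have
$\alpha\le4A$. Applying (i) to $\chi\varphi$ and to $\chi$ gives the error
$O(A^{O(1)}R^{-\kappa}+A^{-2})$, and we take for $A$ a small power of $R$.

The orbit of $(p_1\Z^2,p_2\Z^2)$ is periodic exactly when $p_2^{-1}p_1$
commensurates $\SL_2(\Z)$. This means that $p_2^{-1}p_1=B/\sqrt{\det B}$ for a
primitive integer matrix $B$ of positive determinant, and the volume of the
orbit is then $\gg\det B$. Consequently, if $(p_1\Z^2,p_2\Z^2)$ is within
distance $\varepsilon\le1$ of a periodic orbit of volume at most $R$, there is
an integer matrix $B$ such that
\begin{equation}\label{eq:periodic}
1\le\det B\ll R,\qquad
(\det B)^{-1/2}\,p_2Bp_1^{-1}=I+O(\varepsilon).
\end{equation}

\subsection{Exponential polynomials}

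\begin{lemma}[Tur\'an--Nazarov inequality, \cite{N}]\label{Naz}
Let $P(\xi)=\sum_{j=1}^nc_je^{\lambda_j\xi}$, and let $E$ be a subset of
positive measure of an interval $J$. Then, with an absolute constant $C$,
\[
\sup_J|P|\le e^{|J|\max|\Re\lambda_j|}\big(C|J|/|E|\big)^{n-1}\sup_E|P|.
\]
\end{lemma}

\begin{lemma}\label{vdC}
Fix $\beta>1$ and let $\psi(\xi)=c_1e^{\beta\xi}+c_2e^{\xi}$ with real
coefficients, not both zero. If $J$ is a subinterval of $[j,j+1]$, then
\[
\int_Je^{2\pi i\psi(\xi)}d\xi\ll\big(|c_1|e^{\beta j}+|c_2|e^j\big)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Since $\beta\ne1$, we have $|\psi'|+|\psi''|\gg|c_1|e^{\beta j}+|c_2|e^j$ on
$J$. Each of the functions $\psi''$, $\psi'\pm\psi''$ changes sign at most
once. Split $J$ at these points and apply the first or the second derivative
test (\cite{T}, Lemmas 4.2 and 4.4) on each piece.
\end{proof}

\section{The mixed moment: preliminary steps}\label{sec:prelim}

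\subsection{Smoothing}

After exchanging the two factors if necessary and rescaling $t$, we may
suppose that the speeds are $1$ and $\beta=b/a>1$. An error is called
\emph{admissible} if it is $O(T^{1-\delta})$ for some fixed $\delta>0$.

Fix $0<\theta<1/10$, to be taken small in terms of $\beta$. Let $T$ be large
and $Y=T^{\theta/10}$. Choose a smooth function $0\le w\le1$, equal to $1$ on
$[1,2]$ and supported in $[1-1/Y,2+1/Y]$, with $w^{(j)}\ll_jY^j$. Put
\begin{equation}
M_w=\int_\R|\zeta(1/2+it)|^2|\zeta(1/2+i\beta t)|^2w(t/T)\,dt.
\end{equation}
By Cauchy's inequality and \eqref{eq:short}, $M_w$ differs from the integral
over $[T,2T]$ by an admissible error. The same is true for the integrals in
Theorem \ref{cusp} and for the main terms. Summing over dyadic intervals, we
see that it suffices to prove all our results with the weight $w(t/T)$.

\subsection{Approximate functional equation}

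For $y>0$ let
\begin{equation}\label{eq:U}
U(y)=\frac1{\pi i}\int_{(1)}\zeta(1+2s)(1-4s^2)e^{s^2}y^{-s}\frac{ds}s.
\end{equation}
Shifting the contour gives, for all $j,A\geq0$,
\begin{equation}\label{eq:Ub}
y^jU^{(j)}(y)\ll_{j,A}\frac{1+|\log y|}{(1+y)^A},\qquad
U(y)=\log\frac1y+2\gamma+O(y)\quad(y\le1).
\end{equation}

\begin{lemma}\label{afe}
For $t\ge2$
\[
|\zeta(1/2+it)|^2=\sum_r\frac{r^{it}}{\sqrt{H(r)}}\,
U\Big(\frac{2\pi H(r)}t\Big)+O(t^{-1/3}).
\]
\end{lemma}

\begin{proof}
Apply Theorem 5.3 of \cite{IK} to $\zeta(s+it)\zeta(s-it)$ with the test
function $(1-4s^2)e^{s^2}$. The polar terms are negligible. By Stirling's
formula the quotient of gamma factors may be replaced by $(t/2\pi)^s$, and on
the line $\Re s=3/5$ this costs $O(t^{-2/5})$. In the resulting sum of
$(m/n)^{it}(mn)^{-1/2-s}$, the common divisors of $m$ and $n$ produce the
factor $\zeta(1+2s)$.
\end{proof}

\subsection{Dyadic decomposition}

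Let $\rho\ge0$ be smooth and supported in $[1/2,2]$, with
$\sum_K\rho(x/K)=1$ for $x\ge1$, where $K=1,2,4,\ldots$ Define
\begin{gather}
D_K(t)=\sum_r\frac{r^{it}}{\sqrt{H(r)}}\,\rho\Big(\frac{H(r)}K\Big)
U\Big(\frac{2\pi H(r)}t\Big),\\
I(K_1,K_2)=\int_\R D_{K_1}(t)\overline{D_{K_2}(\beta t)}\,w(t/T)\,dt.
\end{gather}
The function $D_K$ is real because $H(1/r)=H(r)$. By \eqref{eq:Ub} the terms
with $K>T^{1+\theta}$ are negligible. By \eqref{eq:short} the error in Lemma
\ref{afe} makes an admissible contribution to $M_w$. This proves the following
decomposition.

\begin{prop}\label{split}
Up to an admissible error,
\[
M_w=M^D+M^I+M^C.
\]
Here each term is a sum of $I(K_1,K_2)$ over pairs with
$K_1,K_2\le T^{1+\theta}$. The \emph{diagonal term} $M^D$ consists of the
pairs with $K_1,K_2\le T^\theta$, the \emph{critical term} $M^C$ of those with
$K_1,K_2\ge T^{1-4\theta}$, and the \emph{intermediate term} $M^I$ of the
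others.
\end{prop}

Put $\phi(r_1,r_2)=\log r_1-\beta\log r_2$. A pair of fractions enters
$I(K_1,K_2)$ through the integral
\begin{equation}\label{eq:osc}
\int_\R U\Big(\frac{2\pi H(r_1)}{t}\Big)U\Big(\frac{2\pi H(r_2)}{\beta t}\Big)
w(t/T)e^{it\phi(r_1,r_2)}dt\ll T\log^2T.
\end{equation}
Repeated integration by parts shows that this integral is $O(T^{-10})$ unless
\begin{equation}\label{eq:window}
|\phi(r_1,r_2)|\le Y^2/T.
\end{equation}

\section{Evaluation of the diagonal term}\label{sec:diag}

\begin{prop}\label{diag}
Let $\theta$ be sufficiently small. If $\beta=b/a$ with coprime integers
$a<b$, then up to an admissible error
\[
M^D=\int_\R\mathcal P_{a,b}(t/a)w(t/T)\,dt.
\]
For almost all real $\beta>1$ the same holds with
$\mathcal L(t)\mathcal L(\beta t)$ in place of $\mathcal P_{a,b}(t/a)$.
\end{prop}

\begin{proof}
Let $\beta=b/a$ and $H(r_1),H(r_2)\le2T^\theta$. If $r_1^a\neq r_2^b$, then
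\eqref{eq:spacing} gives $|\phi(r_1,r_2)|\gg T^{-b\theta}$. This contradicts
\eqref{eq:window} when $(b+1)\theta<1$. Hence only the pairs $r_1=r^b$,
$r_2=r^a$ remain.

Write $n=H(r)$, so that $H(r_1)=n^b$ and $H(r_2)=n^a$. For $n^b\le T^\theta/2$
the dyadic weights add up to $1$. By \eqref{eq:Ub} the two values of $U$ in
\eqref{eq:osc} are then $\mathcal L(t/n^b)$ and $\mathcal L(\beta t/n^a)$, up
to $O(T^{\theta-1})$. Since $a+b\ge3$, the larger values of $n$ contribute
\[
\ll T\sum_{n^b>T^\theta/2}2^{\omega(n)}n^{-3/2}\log^2(nT)
\]
to either side of the asserted formula, which is admissible.

Now let $\beta$ vary. For given $r_1$ and $r_2\ne1$, the set of $\beta$ with
$|\phi(r_1,r_2)|<(H(r_1)H(r_2))^{-2}$ has measure
$\ll H(r_1)^{-2}H(r_2)^{-3/2}$ by \eqref{eq:spacing}. These measures have a
finite sum. By the Borel--Cantelli lemma, and by \eqref{eq:spacing} when
$r_2=1$, almost every $\beta$ satisfies
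\[
|\phi(r_1,r_2)|\gg_\beta\big(H(r_1)H(r_2)\big)^{-2}
\quad\text{for all }(r_1,r_2)\ne(1,1).
\]
For such $\beta$ only the pair $(1,1)$ in $M^D$ satisfies \eqref{eq:window}.
\end{proof}

\section{Off-diagonal terms: a curve of lattices}\label{sec:curve}

For $K\ge1$ define
\begin{equation}
g_K=\begin{pmatrix}K^{1/2}&-K^{1/2}\\
\tfrac12K^{-1/2}&\tfrac12K^{-1/2}\end{pmatrix}=d_{\log K}\,g_1,
\qquad\Lambda_K(\xi)=g_Kd_\xi\Z^2.
\end{equation}
Our aim in this section is the following estimate.

\begin{theorem}\label{equi}
Fix $\beta>1$. There exist $0<\delta_0<1/2$ and $l$ such that for all
$K\ge2$, $|c|\le1$ and all Schwartz functions $\Phi_1,\Phi_2$
\begin{equation}\label{eq:equi}
\int_\R\Phi_1(\Lambda_K(\beta\xi+c))
\big(\Phi_2(\Lambda_K(\xi))-\mu(\Phi_2)\big)d\xi
\ll K^{-\delta_0}\|\Phi_1\|_l\|\Phi_2\|_l.
\end{equation}
\end{theorem}

\subsection{Geometry of the curve}

Write $K^{1/2}+\frac i2K^{-1/2}=\varrho e^{i\vartheta}$, so that
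$\tan\vartheta=1/(2K)$. As a subset of $\C$,
\begin{equation}\label{eq:basis}
\Lambda_K(\xi)=\Z\,\varrho e^{\xi/2+i\vartheta}
+\Z\,\varrho e^{-\xi/2-i\vartheta}.
\end{equation}
In particular,
\begin{equation}\label{eq:escape}
\alpha(\Lambda_K(\xi))^2\gg e^{|\xi|}/K,\qquad
\int_\R|\Phi(\Lambda_K(\xi))|\,d\xi\ll\|\Phi\|_2\log 2K.
\end{equation}
A direct computation gives
\begin{equation}\label{eq:conj}
g_Kd_\varepsilon g_K^{-1}=
\begin{pmatrix}\cosh(\varepsilon/2)&2K\sinh(\varepsilon/2)\\
(2K)^{-1}\sinh(\varepsilon/2)&\cosh(\varepsilon/2)\end{pmatrix}.
\end{equation}
For $\varepsilon\ll K^{-3/4}$ this matrix equals $(I+O(1/K))u_{K\varepsilon}$.

\begin{lemma}\label{excursion}
Let $J\subset[-\log K,\log K]$ be an interval of length $O(1)$. For $A\geq1$
\[
|\{\xi\in J:\alpha(\Lambda_K(\xi))>A\}|\ll A^{-2},\qquad
\int_J\alpha(\Lambda_K(\xi))^2d\xi\ll\log 2K.
\]
\end{lemma}

\begin{proof}
The vectors of $\Lambda_K(\xi)$ are
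\[
\Big(K^{1/2}(me^{\xi/2}-ne^{-\xi/2}),\
\tfrac12K^{-1/2}(me^{\xi/2}+ne^{-\xi/2})\Big),\qquad m,n\in\Z.
\]
If $\xi\in J$, a non-zero vector with $mn\le0$ has length at least $1$. So for
a non-zero vector shorter than $1/A$ we may assume $m,n\ge1$, and then
\[
mn\le K/A^2,\qquad|\xi+\log(m/n)|\le A^{-1}(Kmn)^{-1/2}.
\]
There are $O(Z)$ pairs $m,n\geq1$ with $mn\le Z$ and $\log(m/n)$ in a given
interval of bounded length. Partial summation gives the first bound. The
argument also shows that $\alpha\le K^{1/2}$ on $J$, and the second bound
follows.
\end{proof}

\subsection{Base points in the cusp}

We need Theorem \ref{LMW} for base points outside a fixed compact set. The
reduction uses the height function of Eskin, Margulis \& Mozes \cite{EMM}.

\begin{lemma}\label{base}
There are constants $0<\eta_0\le1/64$ and $\kappa_1>0$ with the following
property. Let $S\ge2$ and $R=S^{\eta_0}$. Suppose that both components of
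$\x\in X^2$ have $\alpha\le R$, and that $\x$ is at distance at least
$S^{-1/4}$ from every periodic orbit of volume at most $R$. Then for
normalized $\varphi$
\[
\Av(\varphi;S,\x)=(\mu\times\mu)(\varphi)+O(S^{-\kappa_1}).
\]
\end{lemma}

\begin{proof}
We may assume that $S$ is large. For an integer $N\geq2$ put
$\x^{(j)}=d_{\log N}u_{j/N}\x$. Since
$d_{\log N}u_{(j+s)/N}\x=u_s\x^{(j)}$, we have
\begin{equation}\label{eq:tree}
\Av(\varphi;S,\x)=\frac1N\sum_{j=0}^{N-1}\Av(\varphi;S/N,\x^{(j)}).
\end{equation}
Let $V(\Lambda_1,\Lambda_2)=\alpha(\Lambda_1)^{1/2}+\alpha(\Lambda_2)^{1/2}\geq1$.
For a unit vector $v=(v_1,v_2)$
\[
\int_0^1|d_{\log N}u_sv|^{-1/2}ds
\le N^{-1/4}\int_0^1|v_1+sv_2|^{-1/2}ds\ll N^{-1/4}.
\]
If $\alpha(\Lambda)$ is large in terms of $N$, a shortest vector of $\Lambda$
remains shortest under all the maps $d_{\log N}u_s$, $0\le s\le1$. Otherwise
all the images of $\Lambda$ have $\alpha\ll_N1$. Moreover, $u_s$ changes
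$\alpha$ by a factor at most $2$ when $|s|\le1$. We can therefore fix $N$ and
$V_0$ such that for all $\x$
\[
\frac1N\sum_jV(\x^{(j)})\le\frac14V(\x)+V_0.
\]
Outside the compact set $\Omega=\{V\le4V_0\}$ the right-hand side is at most
$V(\x)/2$.

Iterate \eqref{eq:tree}, stopping at a point as soon as it lies in $\Omega$,
and in any case after $k=\lceil\log_2R\rceil$ steps. The final points outside
$\Omega$ have total weight at most $2^{-k}V(\x)\ll R^{-1/2}$.

A final point in $\Omega$ has the form $d_{i\log N}u_s\x$ with $i\le k$ and
$0\le s\le1$, and the corresponding length is $S/N^i$. Here $N^i\ll R^C$ with
$C=\log_2N$. Take $\eta_0\le1/(2A_0+4C)$, so that $S/N^i\ge R^{A_0}$. If
alternative (ii) of Theorem \ref{LMW} held at this point, then $\x$ would lie
within distance
\[
O\big(R^{A_0+2C}(\log S)^{A_0}/S\big)<S^{-1/4}
\]
of the same periodic orbit, contrary to the hypothesis. Hence \eqref{eq:norm}
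holds at every final point in $\Omega$, and the lemma follows.
\end{proof}

\subsection{Avoiding periodic orbits}

Put
\begin{equation}
\x_K(\xi)=\big(\Lambda_{K/\beta}(\beta\xi+c),\ \Lambda_K(\xi)\big)\in X^2.
\end{equation}
The first index is chosen so that both components move with the same speed
along the unipotent flow.

\begin{lemma}\label{avoid}
Let $K$ be large, and let $J$ be a closed interval of length $1$ on which
$\beta|\xi|+1\le\log(K/\beta)$. Let $R\ge1$ and $0<\varepsilon\le1$. The set of
$\xi\in J$ for which $\x_K(\xi)$ is within distance $\varepsilon$ of a periodic
orbit of volume at most $R$ has measure $\ll\varepsilon^{1/4}R^2\log K$.
\end{lemma}

\begin{proof}
We may assume that $\varepsilon$ is small. For an integer matrix $B$ with
$1\le\det B\ll R$ put
\[
E_B(\xi)=(e_{ij}(\xi))=
(\det B)^{-1/2}\,g_Kd_\xi\,B\,d_{-\beta\xi-c}\,g_{K/\beta}^{-1}.
\]
Let $\|\cdot\|$ be the largest absolute value of an entry. By
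\eqref{eq:periodic}, the set in question is covered by the sets
\[
J_B=\{\xi\in J:\|E_B(\xi)-I\|\le C\varepsilon\}
\]
with a suitable constant $C$. We compare $J_B$ with
\[
J_B^+=\{\xi\in J:\|E_B(\xi)-I\|<1\}.
\]

The entries of $E_B-I$ belong to the space $\mathcal E$ spanned by the five
functions $e^{\lambda\xi}$ with $\lambda=0,\pm(\beta-1)/2,\pm(\beta+1)/2$. By
\eqref{eq:conj},
\[
E_B'=\begin{pmatrix}0&K\\\frac1{4K}&0\end{pmatrix}E_B
-E_B\begin{pmatrix}0&K\\\frac{\beta^2}{4K}&0\end{pmatrix}.
\]
It follows that $e_{12}'=K(e_{22}-e_{11})$, that
$e_{12}''=\frac{1+\beta^2}4e_{12}-2K^2e_{21}$, and that
\begin{equation}\label{eq:schwarz}
e_{12}'''-\frac{1+\beta^2}4e_{12}'=\frac K2(\beta^2e_{22}-e_{11}).
\end{equation}
Suppose that $J_B$ is not empty. At a point of $J_B$ the right-hand side of
\eqref{eq:schwarz} is $\frac K2(\beta^2-1+O(\varepsilon))\gg K$. This is where
the speeds must be distinct. The space $\mathcal E$ is finite-dimensional and
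invariant under translation and differentiation, so $\sup_J|e_{12}|\gg K$. In
particular $J_B^+\ne J$.

Hence on each connected component of $J_B^+$ some entry of $E_B-I$ has
absolute value with supremum $1$. Applying Lemma \ref{Naz} to this entry and
summing over the components, we obtain
\begin{equation}\label{eq:good}
|J_B|\ll\varepsilon^{1/4}|J_B^+|.
\end{equation}

It remains to bound the overlap of the sets $J_B^+$. Let
$\x_K(\xi)=(\Lambda_1,\Lambda_2)$ and $\alpha_i=\alpha(\Lambda_i)$. If
$\xi\in J_B^+$, then $\sqrt{\det B}\,E_B(\xi)$ is a linear map of norm
$O(\sqrt R)$ which takes $\Lambda_1$ into $\Lambda_2$, and this map determines
$B$. A reduced basis of $\Lambda_1$ consists of vectors of lengths
$1/\alpha_1$ and $O(\alpha_1)$. By \eqref{eq:points}, the number of such maps
is
\[
\ll R^2\Big(1+\frac{\alpha_2}{\alpha_1}\Big)
\Big(1+\frac{1}{\alpha_1\alpha_2}\Big)(1+\alpha_1\alpha_2)
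\Big(1+\frac{\alpha_1}{\alpha_2}\Big)\ll R^2(\alpha_1^2+\alpha_2^2).
\]
Lemma \ref{excursion} now gives $\sum_B|J_B^+|\ll R^2\log K$. Together with
\eqref{eq:good}, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{equi}}

By \eqref{eq:escape} we may assume that $K$ is large. Since
$\Lambda_K=d_{\log\beta}\Lambda_{K/\beta}$, we can replace $\Phi_1$ by a fixed
translate and write the integral as
\[
\int_\R\varphi(\x_K(\xi))\,d\xi,\qquad
\varphi(\Lambda_1,\Lambda_2)=\Phi_1(\Lambda_1)\big(\Phi_2(\Lambda_2)-\mu(\Phi_2)\big).
\]
Suppose that $\|\Phi_1\|_l,\|\Phi_2\|_l\le1$ with $l$ large. Then $\varphi$ is
normalized and has mean zero. Fix $\nu$, $\nu'$ with
\[
\frac1{\beta+1}<\nu<\frac1\beta<\nu'<1.
\]
We show that each of the following three ranges contributes at most a constant
times a negative power of $K$.

\subsubsection{Case 1: $|\xi|\le\nu\log K$}

Let $S=K^{\min(1/4,(1-\beta\nu)/2)}$. Replacing $\xi$ by $\xi+sS/K$ in the
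integrand and averaging over $0\le s\le1$ changes the integral by $O(S/K)$. By
the remark after \eqref{eq:conj}, the point $\x_K(\xi+sS/K)$ is within
$O(1/K)$ of
\[
u_{sS}\,\x_K(\xi)=d_{\log S}\,u_s\,\x_{K/S}(\xi).
\]
The contribution of this range is therefore
\[
\int_{|\xi|\le\nu\log K}\Av\big(\varphi;S,\x_{K/S}(\xi)\big)\,d\xi+O(K^{-1/2}).
\]
Let $R=S^{\eta_0}$. Our choice of $S$ allows us to apply Lemmas
\ref{excursion} and \ref{avoid} to the curve $\x_{K/S}$, on $O(\log K)$ unit
intervals covering the range. They show that the hypotheses of Lemma
\ref{base} hold outside a set of $\xi$ of measure
\[
\ll\big(R^{-2}+S^{-1/16}R^2\big)\log^2K
\ll\big(S^{-2\eta_0}+S^{-1/32}\big)\log^2K.
\]
On this set the integrand is $O(1)$, and elsewhere it is $O(S^{-\kappa_1})$.

\subsubsection{Case 2: $\nu\log K<|\xi|\le\nu'\log K$}

Let $\xi>0$. By \eqref{eq:basis},
\[
\Lambda_K(\xi)=e^{-i\vartheta}y^{-1/2}(\Z+\Z z),\qquad
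z=x+iy=e^{\xi+2i\vartheta}.
\]
Thus, in the notation \eqref{eq:F}, the integrand is
$F(z_1)\big(G(z_2)-\mu(\Phi_2)\big)$, where $F$ and $G$ correspond to $\Phi_1$
and $\Phi_2$, and
\[
x_1=\lambda_1e^{\beta\xi},\quad y_1=\lambda_1'e^{\beta\xi}/K,\qquad
x_2=\lambda_2e^{\xi},\quad y_2=\lambda_2'e^{\xi}/K.
\]
The numbers $\lambda_i,\lambda_i'\asymp1$ do not depend on $\xi$.

Consider the part of the range in $[j,j+1]$, and expand both factors in Fourier
series with indices $m$ and $n$. By \eqref{eq:horo}, the term $m=n=0$ is
$O(K^{-\kappa_0(1-\nu')})$. To the other terms we apply Lemma \ref{vdC} and
partial integration. In view of \eqref{eq:coeff}, those with $m\ne0$
contribute
\[
\ll\sup_\xi\sum_{m\ne0}\frac{F_m^*(y_1)}{(|m|e^{\beta j})^{1/2}}
\Big(1+\sum_nG_n^*(y_2)\Big)
\ll\Big(\frac K{e^{(\beta+1)j}}\Big)^{1/2}\log K,
\]
and those with $m=0$, $n\neq0$ contribute $O(e^{-j/2}\log K)$. Since
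$j\geq\nu\log K-1$ and $(\beta+1)\nu>1$, each of these bounds saves a power of
$K$. There are $O(\log K)$ values of $j$.

For $\xi<0$ the argument is the same, starting from
$\Lambda_K(\xi)=e^{i\vartheta}y^{-1/2}(\Z+\Z z)$ with $z=-e^{-\xi-2i\vartheta}$.

\subsubsection{Case 3: $|\xi|>\nu'\log K$}

By \eqref{eq:escape} the first factor is $O(Ke^{-\beta|\xi|})$, and the second
is bounded. This range contributes $O(K^{1-\beta\nu'})$. The proof of Theorem
\ref{equi} is complete. \qed

\section{Off-diagonal terms: estimation}\label{sec:off}

\begin{theorem}\label{off}
If $\theta$ is sufficiently small in terms of $\beta$, then $M^I$ and $M^C$
are admissible errors.
\end{theorem}

Together with Propositions \ref{split} and \ref{diag}, this proves Main
Theorem \ref{main} and Theorem \ref{generic}.

\subsection{Fractions as lattice vectors}

Let $Q\ge2$. We say that a function on $\R$ is \emph{$Q$-smooth} if its $j$-th
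derivative is $O_j(Q^{j+2})$ for every $j\ge0$.

\begin{lemma}\label{Siegel}
Let $W$ and $h$ be $Q$-smooth functions supported in $[1/Q,Q]$ and $[-1,1]$,
respectively, and let $K\ge2$. There is $\Phi\in C_c^\infty(X)$ such that
\[
\Phi(\Lambda_K(\xi))=\sum_rW\Big(\frac{H(r)}K\Big)h\big(K(\xi+\log r)\big)
\qquad(\xi\in\R),
\]
\[
\mu(\Phi)=\frac3{\pi^2}\int W\int h,\qquad\|\Phi\|_l\ll_lQ^{O_l(1)}.
\]
\end{lemma}

\begin{proof}
For $v\in\R^2$ write $g_K^{-1}v=(p,q)$. If $p,q>0$, put $s=pq/K$,
$\tau=K\log(p/q)$ and $\Psi(v)=W(s)h(\tau)$. Otherwise put $\Psi(v)=0$. Let
$\Phi(\Lambda)$ be the sum of $\Psi$ over the primitive vectors of $\Lambda$.

For the vectors of $\Lambda_K(\xi)$ we have $(p,q)=(me^{\xi/2},ne^{-\xi/2})$,
which gives the first formula. The second is Siegel's mean value formula
\cite{Si}, because $dv=dp\,dq=\frac12\,ds\,d\tau$.

On the support of $\Psi$
\[
v=\sqrt s\,\Big(2K\sinh\frac\tau{2K},\ \cosh\frac\tau{2K}\Big),
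\]
and conversely $s=v_2^2-v_1^2/(4K^2)$, $\tau=2K\artanh(v_1/(2Kv_2))$. Hence
$\Psi$ is supported in $Q^{-1/2}\le|v|\le3Q^{1/2}$, and its derivatives of
order at most $l$ are $\ll Q^{O_l(1)}$, uniformly in $K$. If
$\alpha(\Lambda)>3Q^{1/2}$, no primitive vector of $\Lambda$ lies in this
annulus. Otherwise there are $O(Q)$ of them by \eqref{eq:points}. The bound for
$\|\Phi\|_l$ follows.
\end{proof}

\subsection{The intermediate term}

\begin{lemma}\label{count}
There is $0<\eta\le1$, depending only on $\beta$, such that for $K\ge2$ and
$1\le\Delta\le K^\eta$
\[
\#\Big\{(r_1,r_2):\ H(r_1),H(r_2)\le K,\ |\phi(r_1,r_2)|\le\frac1{K\Delta}\Big\}
\ll\frac{K\log K}\Delta.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:spacing}, each fraction belongs to $O(1)$ of these pairs. By
\eqref{eq:number}, we may thus assume that $\Delta\ge3$ and count only the
pairs with $H(r_1),H(r_2)\geq K/\Delta$. Let $\mathcal N$ be their number.

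Apply Lemma \ref{Siegel} with $Q=2\Delta$ and functions $0\le W,h\le1$ chosen
as follows. The function $W$ equals $1$ on $[1/\Delta,1]$ and is supported in
$[1/(2\Delta),2]$. The function $h$ equals $1$ on $[-2/\Delta,2/\Delta]$ and is
supported in $[-3/\Delta,3/\Delta]$. Then
\[
\mu(\Phi)\ll\Delta^{-1},\qquad
\int_\R\Phi(\Lambda_K(\beta\xi))\,d\xi\ll\Delta^{-1}\log K.
\]
If $(r_1,r_2)$ is one of our pairs and $|\xi+\log r_2|\le1/(\beta K\Delta)$,
then $|\beta\xi+\log r_1|\le2/(K\Delta)$. By positivity and Theorem \ref{equi},
\[
\frac{\mathcal N}{K\Delta}\ll
\int_\R\Phi(\Lambda_K(\beta\xi))\Phi(\Lambda_K(\xi))\,d\xi
\ll\frac{\log K}{\Delta^2}+\Delta^{O(1)}K^{-\delta_0}.
\]
The first term dominates when $\eta$ is small.
\end{proof}

Consider a pair $(K_1,K_2)$ in $M^I$, and put $K=\max(K_1,K_2)$,
$K'=\min(K_1,K_2)$. Let $\mathcal N$ be the number of solutions of
\eqref{eq:window} with $H(r_i)\le2K_i$. By \eqref{eq:osc}, \eqref{eq:number}
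and \eqref{eq:spacing},
\begin{equation}\label{eq:triv}
I(K_1,K_2)\ll\frac{T\log^2T}{\sqrt{KK'}}\,\mathcal N+1,\qquad
\mathcal N\ll K'\Big(1+\frac{KY^2}T\Big)\log T.
\end{equation}

Suppose first that $K\ge T^{1-\theta}$. Then $K'<T^{1-4\theta}$, and
\eqref{eq:triv} gives
\[
I(K_1,K_2)\ll T^{1-3\theta/2}Y^2\log^3T\ll T^{1-\theta}.
\]

Otherwise $T^\theta<K<T^{1-\theta}$. Let $\Delta=T^{\theta\eta/2}$, so that
$\Delta\le K^\eta$ and $Y^2/T\le1/(2K\Delta)$. Lemma \ref{count} and
\eqref{eq:triv} give
\[
\mathcal N\ll\min(K',K/\Delta)\log T\le(KK'/\Delta)^{1/2}\log T.
\]
Hence $I(K_1,K_2)\ll T^{1-\theta\eta/4}\log^3T$. There are $O(\log^2T)$ pairs
$(K_1,K_2)$, so $M^I$ is admissible.

\subsection{The critical term}

To a Schwartz function $\Phi$ we attach
\begin{equation}\label{eq:A}
\mathcal A_\Phi(t)=\sqrt T\int_\R\Phi(\Lambda_T(\xi))e^{-it\xi}d\xi.
\end{equation}

\begin{lemma}\label{Planch}
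Let $\mu(\Phi_2)=0$, and let $w_1$ be $Q$-smooth and supported in $[1/2,3]$.
Then
\[
\int_\R\mathcal A_{\Phi_1}(t)\overline{\mathcal A_{\Phi_2}(\beta t)}\,
w_1(t/T)\,dt\ll Q^4T^{1-\delta_0}\|\Phi_1\|_l\|\Phi_2\|_l.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:conj} and \eqref{eq:escape}, the functions
$\Phi_i(\Lambda_T(\xi))$ decay rapidly on $\R$ together with their
derivatives. Plancherel's formula gives
\[
\int_\R\mathcal A_{\Phi_1}(t)\overline{\mathcal A_{\Phi_2}(\beta t)}\,e^{ict}dt
=2\pi T\int_\R\Phi_1(\Lambda_T(\beta\xi+c))\overline{\Phi_2(\Lambda_T(\xi))}\,d\xi.
\]
Write $w_1(x)=\int\widetilde w(v)e^{ivx}dv$, where
$\widetilde w(v)\ll Q^4(1+v^2)^{-1}$, and take $c=v/T$. For $|v|\le T$ apply
Theorem \ref{equi}. By \eqref{eq:escape}, the range $|v|>T$ contributes
$O(Q^4\|\Phi_1\|_l\|\Phi_2\|_l\log T)$.
\end{proof}

Fix a non-negative smooth function $h_0\not\equiv0$ supported in
$|\tau|\le1/(3\beta)$, and put $h=h_0'$. Then $\int h=0$, whereas
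\[
\widehat h(x)=\int_\R h(\tau)e^{-ix\tau}d\tau=ix\int_\R h_0(\tau)e^{-ix\tau}d\tau
\]
does not vanish for $0<x\le3\beta$. With this $h$ and $K=T$, the function
$\Phi$ of Lemma \ref{Siegel} has mean zero and satisfies
\begin{equation}\label{eq:block}
\mathcal A_\Phi(t)=\frac{\widehat h(t/T)}{\sqrt T}\sum_rW\Big(\frac{H(r)}T\Big)r^{it}.
\end{equation}

Now let $T^{1-4\theta}\le K\le T^{1+\theta}$ and $\Re s=1$. Denote by
$\Phi_{K,s}$ the function obtained in this way from
\[
W(x)=x^{-1/2-s}\rho(xT/K).
\]
We can take $Q=2T^{4\theta}|s|$, so that
$\|\Phi_{K,s}\|_l\ll(T^{\theta}|s|)^{O(1)}$. By \eqref{eq:U} and
\eqref{eq:block}, for $T/2\le t\le3\beta T$
\begin{equation}\label{eq:DK}
D_K(t)=\frac1{\pi i}\int_{(1)}\zeta(1+2s)(1-4s^2)e^{s^2}
\Big(\frac t{2\pi T}\Big)^s
\frac{\mathcal A_{\Phi_{K,s}}(t)}{\widehat h(t/T)}\,\frac{ds}s.
\end{equation}
Insert \eqref{eq:DK} for both factors of $I(K_1,K_2)$, and apply Lemma
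\ref{Planch} with
\[
w_1(x)=\frac{w(x)\,x^{s_1+\overline{s_2}}}
{\widehat h(x)\overline{\widehat h(\beta x)}}.
\]
The resulting bound is polynomial in $|s_1|$ and $|s_2|$, so the two contour
integrals converge absolutely. We obtain
\[
I(K_1,K_2)\ll T^{1-\delta_0+C\theta},
\]
where $C$ does not depend on $\theta$. Hence $M^C$ is admissible for
$\theta<\delta_0/(2C)$, and Theorem \ref{off} is proved. \qed

\section{Hardy functions of cusp forms}\label{sec:cusp}

It remains to prove Theorem \ref{cusp}. We regard $f$ as a function of
lattices:
\[
\Phi_f(\Z\omega_1+\Z\omega_2)=\omega_2^{-k}f(\omega_1/\omega_2),
\qquad\Im(\omega_1/\omega_2)>0.
\]
This is a Schwartz function on $X$ because $f$ is cuspidal. It has mean zero
because rotations act on it by a non-trivial character. The next lemma is
Hardy's device of rotating the contour in a Mellin integral (see \cite{T},
Chapter X).

\begin{lemma}\label{Hardy}
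We have $\mathcal A_{\Phi_f}(t)=m_T(t/T)Z_f(t)$, where $1/m_T$ and each of its
derivatives are bounded on compact subsets of $(0,\infty)$, uniformly for
large $T$.
\end{lemma}

\begin{proof}
By \eqref{eq:basis} with $K=T$,
\[
\Phi_f(\Lambda_T(\xi))=\varrho^{-k}e^{ik\vartheta}e^{k\xi/2}f(e^{\xi+2i\vartheta}).
\]
The identity
\[
\int_0^\infty f(xe^{2i\vartheta})x^{s}\frac{dx}x
=e^{i(\pi/2-2\vartheta)s}(2\pi)^{-s}\Gamma(s)L\Big(s-\frac{k-1}2,f\Big)
\]
follows for large $\Re s$ by termwise integration, and both sides are entire.
Take $s=k/2-it$ and use the functional equation in the form
$Z_f(-t)=i^kZ_f(t)$. This gives the asserted formula with
\[
m_T(x)=i^k(2\pi)^{-k/2}\sqrt T\varrho^{-k}
e^{(\pi/2-2\vartheta)xT}|\Gamma(k/2+ixT)|.
\]
As $T\to\infty$, we have $\varrho\sim\sqrt T$ and $2\vartheta T\to1$. By
Stirling's formula $m_T(x)$ converges to $i^k(x/2\pi)^{(k-1)/2}e^{-x}$, locally
uniformly together with all derivatives.
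\end{proof}

Lemmas \ref{Planch} and \ref{Hardy} show that
\[
\int_\R Z_f(t)Z_g(\beta t)w(t/T)\,dt\ll Y^4T^{1-\delta_0},
\]
which is admissible for small $\theta$. This proves \eqref{eq:fg}.

For \eqref{eq:fz}, let $(a',b')$ be either $(1,\beta)$ or $(\beta,1)$. By Lemma
\ref{afe} and \eqref{eq:short} it suffices to bound
\[
I(K)=\int_\R Z_f(a't)D_K(b't)w(t/T)\,dt,\qquad K\le T^{1+\theta}.
\]
If $K\ge T^{1-4\theta}$, then \eqref{eq:DK} and Lemmas \ref{Planch} and
\ref{Hardy} give $I(K)\ll T^{1-\delta_0+C\theta}$ as before. Both functions on
$X$ have mean zero, so their order does not matter.

If $K<T^{1-4\theta}$, we estimate each term of $D_K$ separately. Fourier
inversion in \eqref{eq:A} gives, for every $\xi$,
\[
\int_\R\mathcal A_{\Phi_f}(t)e^{it\xi}dt
=2\pi\sqrt T\,\Phi_f(\Lambda_T(\xi))\ll\sqrt T.
\]
The weight $w(x)U\big(2\pi H(r)/(b'xT)\big)/m_T(a'x)$ has a Fourier transform
of $L^1$-norm $O(Y^2\log T)$. Therefore
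\[
I(K)\ll\sqrt T\,Y^2\log T\sum_{H(r)\le2K}H(r)^{-1/2}\ll T^{1-2\theta}Y^2\log^2T.
\]
Summing over $K$ gives an admissible error, which completes the proof of
Theorem \ref{cusp}. \qed

\end{document}
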